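\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[title]{appendix}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{assumption}{Assumption}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EW}{\mathbf{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\kb}[2]{|#1\rangle\langle #2|}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ran}{Ran}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

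\begin{document}
\title{\bf Logarithmic Spreading in the Anderson Model\\ with One Noisy Site}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Anderson model on $\Z^d$ in the regime of complete exponential
localization, and add white noise to the potential at a single site. Numerical and
heuristic work in one dimension predicts that wave packets then spread
logarithmically in time. We prove this in every dimension and for every strength of
the noise. On the scale $\log t$, the position distribution converges in
probability to a deterministic profile, given by the density of states and the
decay rates of the Green function.

We also show that the matrix elements of the propagator become independent complex
Gaussians with variance of order $(\log t)^{-d}$, and that the entanglement entropy
of free fermions released from a half-space grows like $(\log t)^d$. Both constants
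are identified. The proofs rest on an estimate which shows that the moments of the
propagator are almost invariant under all unitary rotations of the eigenfunctions
whose weight at the noisy site is somewhat larger than $1/t$.
\end{abstract}

\section{Introduction}

A quantum particle in a sufficiently disordered lattice stays near its starting
point for all time. This is Anderson localization \cite{And}. It is an interference
effect in a static medium, and a basic question is how much time dependence it can
withstand. It survives small, spatially localized perturbations that are periodic
in time, whereas noise acting at every site turns it into diffusion.

This paper determines what happens when the noise acts at one site only.
Localization is destroyed, however weak the noise is, and the particle spreads over
a region of radius proportional to $\log t$.

We begin with some notation. Let $d\ge1$, and let $(V_x)_{x\in\Z^d}$ be independent
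real random variables with a common bounded, compactly supported density $g$. The
Anderson Hamiltonian on $\ell^2(\Z^d)$ is
\[
(H\psi)(x)=-\sum_{|y-x|=1}\psi(y)+V_x\psi(x).
\]
Its spectrum lies in a deterministic compact interval $J$. Let $W$ be a real
standard Brownian motion independent of $V$. We use the following conventions.
\begin{itemize}
\item $\PP$ and $\E$ refer to all the randomness, and $\EW$ is the expectation with
$V$ held fixed.
\item $(\delta_x)$ is the standard basis, $X$ is the position operator, and
$\kb{u}{v}$ is the operator $\psi\mapsto\ip{v}{\psi}u$. We put
$P=\kb{\delta_0}{\delta_0}$.
\item $\|\cdot\|$ is the vector or operator norm, and $\|\cdot\|_2$ is the
Hilbert--Schmidt norm. Conjugates and transposes are taken in the standard basis.
\end{itemize}

Fix $\sigma>0$. We study the Stratonovich equation
\begin{equation}\label{eq}
i\,d\psi_t=H\psi_t\,dt+\sigma P\psi_t\circ dW_t .
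\end{equation}

\begin{definition}
A solution of \eqref{eq} is a continuous adapted $\ell^2(\Z^d)$-valued process with
\[
\psi_t=\psi_0-\int_0^t\Big(iH+\frac{\sigma^2}{2}P\Big)\psi_s\,ds
-i\sigma\int_0^tP\psi_s\,dW_s,\qquad t\ge0 .
\]
\end{definition}

The solution is unique and has the form $\psi_t=U_t\psi_0$, where $e^{itH}U_t-I$
solves an affine It\^o equation in the Hilbert--Schmidt class. By It\^o's formula,
the propagator $U_t$ is unitary. Assuming that $H$ is exponentially localized, we
prove three results.

\smallskip
1. {\bf Logarithmic Spreading and the Limit Profile} (Theorem \ref{thm1}).
For every normalized initial state, the distribution $|\psi_t(x)|^2$, viewed on the
scale $\log t$, converges to a deterministic probability density. No average over
the noise or the disorder is taken. In one dimension this gives the exact constant
in the law $\ip{\psi_t}{X^2\psi_t}\sim c\,(\log t)^2$.

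\smallskip
2. {\bf Gaussian Statistics of the Propagator} (Theorem \ref{thm2}).
After multiplication by $(\log t)^{d/2}$, the entries $\ip{\delta_x}{U_t\delta_y}$
converge to independent complex Gaussians. In particular, the return probability is
of exact order $(\log t)^{-d}$.

\smallskip
3. {\bf Particle Transport and Entanglement} (Theorem \ref{thm3}).
If free fermions initially fill a half-space, then the number of transferred
particles and the entanglement entropy near the noisy site are asymptotic to
explicit multiples of $(\log t)^d$.

\smallskip
The static theory is well developed. Exponential dynamical localization holds at
every disorder in one dimension \cite{KS}, and at large disorder in every dimension
\cite{Aiz,AM}; see the monograph \cite{AW}. Soffer and Wang \cite{SoW} and Bourgain
and Wang \cite{BW} proved that localization at large disorder is stable under small,
spatially localized perturbations that are periodic or, for most frequencies,
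quasi-periodic in time. For noise acting throughout the lattice, diffusion in the
mean was established by Schenker \cite{Sch} and by Fr\"ohlich and Schenker
\cite{FS}. For Markovian potentials, Pillet \cite{Pil} obtained qualitative criteria
of RAGE type for escape from bounded regions. These give no rate.

Noise at a single site of an Anderson chain was studied by Lezama and Bar Lev
\cite{LB}, partly as a model of an ergodic inclusion in an insulator. They observed
numerically that particle transport and entanglement grow logarithmically, and they
explained this by a classical master equation for hopping between localized states.
The recent preprint \cite{Pla} derives long-time profiles and spreading coefficients
for localized chains, again within a classical master equation. The picture of
equipartition among the states that the noise has had time to reach is due to these
works. A logarithmic upper bound on the spreading is an easy consequence of
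localization and Duhamel's formula. We know of no earlier proof of a matching lower
bound for \eqref{eq}, even for $d=1$. The results below concern the quantum dynamics
itself, give exact asymptotics, and hold in all dimensions.

Our main tool is the invariance estimate of Theorem \ref{inv}. In the equation for
the moments of $U_t$, the It\^o correction is minus the square of the noise
operator. An energy identity therefore forces the moments to be almost annihilated
by that operator. We spread this information by commutators, as in the Lie algebraic
criterion for controllability \cite{JS}. Convergence to Haar measure for a fixed,
finite, randomly driven system was studied in \cite{BBK}. Here the dimension grows
with time, and the point is to lose only powers of $\log t$. To count the states
involved we also need sharp lower bounds on distant eigenfunctions at the origin.
For $d\ge2$ there is no deterministic bound of this kind. We obtain one from the
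randomness of $V$, using the rank-one methods of \cite{AM,SW} and a subadditivity
argument of the kind used below the spectrum by Zerner \cite{Zer}. For lower bounds
on strips, see Goldsheid and Sodin \cite{GS}.

The paper is arranged as follows. Section \ref{s-main} states the results, and
Section \ref{s-inv} proves the invariance estimate. The three theorems are proved in
Sections \ref{s-1}--\ref{s-3}. The appendices contain two auxiliary facts, on level
spacing and on the logarithmic light cone.

\section{The main results}\label{s-main}

The eigenfunction correlator is $Q(x,y)=\sup|\ip{\delta_x}{f(H)\delta_y}|$, where
the supremum is over Borel functions with $|f|\le1$. The following assumption is in
force throughout.

\begin{assumption}\label{loc}
There are $C_0,c_0>0$ such that $\E\,Q(x,y)\le C_0e^{-c_0|x-y|}$ for all
$x,y\in\Z^d$.
\end{assumption}

\begin{remark}
For $d=1$ this holds for every $g$ as above \cite{KS}. For $d\ge2$ it holds when $V$
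is multiplied by a sufficiently large constant \cite{Aiz,AW}.
\end{remark}

Put $R_0=2/c_0$ and $G(x,y;z)=\ip{\delta_x}{(H-z)^{-1}\delta_y}$. Let $\mu_x$ be the
spectral measure of $H$ for $\delta_x$, and let $\nu=\E\mu_0$ be the density of
states measure. It is absolutely continuous, by Wegner's estimate. The limit profile
is defined as follows.

\begin{proposition}\label{profile}
For almost every $E\in J$, the limit
\[
L_E(x)=-\lim_{n\to\infty}\frac1n\,\E\log|G(0,nx;E+i0)|,\qquad x\in\Z^d,
\]
exists and extends to a seminorm on $\R^d$. The function
\[
\varrho(u)=\nu\{E:\ 2L_E(u)\le1\},\qquad u\in\R^d,
\]
is even, equals $1$ near the origin, and vanishes almost everywhere on
$\{|u|>R_0\}$. In particular,
\[
\kappa=\int_{\R^d}\varrho(u)\,du\in(0,\infty).
\]
\end{proposition}

\begin{theorem}\label{thm1}
Let $\sigma>0$ and $\|\psi_0\|=1$. For every bounded continuous $f:\R^d\to\R$,
\begin{equation}\label{lim1}
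\sum_{x}f\Big(\frac{x}{\log t}\Big)|\psi_t(x)|^2\longrightarrow
\frac1\kappa\int_{\R^d}f(u)\varrho(u)\,du
\end{equation}
in probability as $t\to\infty$. If $\psi_0$ is deterministic and finitely supported,
then for every $p>0$,
\begin{equation}\label{lim2}
\frac1{(\log t)^p}\sum_x|x|^p|\psi_t(x)|^2\longrightarrow
\frac1\kappa\int_{\R^d}|u|^p\varrho(u)\,du\qquad\text{in }L^1(\PP).
\end{equation}
\end{theorem}

\begin{remark}
The limit depends neither on $\sigma$ nor on $\psi_0$. In \eqref{lim1} the initial
state may depend measurably on $V$. For example, it may be an eigenfunction of $H$.
\end{remark}

In one dimension the constants are given by the Lyapunov exponent $\gamma(E)$ of the
transfer matrices.

\begin{corollary}\label{cor1}
Let $d=1$, with arbitrary disorder strength. Then
$\varrho(u)=\nu\{E:2\gamma(E)|u|\le1\}$ and $\kappa=\int\gamma^{-1}d\nu$. For every
deterministic, finitely supported unit vector $\psi_0$,
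\[
\frac{\ip{\psi_t}{X^2\psi_t}}{(\log t)^2}\longrightarrow
\frac{\int\gamma^{-3}\,d\nu}{12\int\gamma^{-1}\,d\nu}\qquad\text{in }L^1(\PP).
\]
\end{corollary}

The next theorem describes the wave function at fixed sites.

\begin{theorem}\label{thm2}
For every finite $\Lambda\subset\Z^d$, the random matrix
\[
\Big(\sqrt{\kappa(\log t)^d}\,\ip{\delta_x}{U_t\delta_y}\Big)_{x,y\in\Lambda}
\]
converges in distribution to a matrix of independent standard complex Gaussians.
Moreover, $\kappa(\log t)^d\,\EW|\ip{\delta_x}{U_t\delta_y}|^2\to1$ in probability
for all $x,y$.
\end{theorem}

Finally, consider free fermions with one-particle propagator $U_t$. Initially they
occupy exactly the sites of $D=\{x:x_1<0\}$. Fix $R\ge R_0$ and set
\[
A_t=\{x\in\Z^d:\ x_1\ge0,\ |x|_\infty\le R\log t\},\qquad
K_t=\one_{A_t}U_t\one_DU_t^*\one_{A_t}.
\]
For a given realization of $V$ and $W$, the mean number of particles in $A_t$ is
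$\Tr K_t$. The entanglement entropy of $A_t$ is $\Tr h(K_t)$, where
$h(s)=-s\log s-(1-s)\log(1-s)$; see \cite{Pes}.

\begin{theorem}\label{thm3}
As $t\to\infty$, in probability,
\[
\frac{\Tr K_t}{(\log t)^d}\longrightarrow\frac\kappa4,\qquad
\frac{\Tr h(K_t)}{(\log t)^d}\longrightarrow\Big(\log2-\frac12\Big)\kappa .
\]
\end{theorem}

\begin{remark}
The number $\log2-\frac12$ is the known half-system entropy, per mode of the whole
system, of a random fermionic Gaussian state \cite{BHK}. All three theorems thus say
that $U_t$ behaves like a Haar unitary on about $\kappa(\log t)^d$ modes.
\end{remark}

\begin{remark}
We do not claim almost sure convergence. The density $g$ is used in an essential
way, so Bernoulli potentials are not covered.
\end{remark}

\section{Invariance estimate for the propagator}\label{s-inv}

Under Assumption \ref{loc}, the spectrum of $H$ is almost surely pure point
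\cite{AW} and simple \cite{Sim}. Let $(\phi_j)$ be a real orthonormal eigenbasis with
eigenvalues $E_j$. Then $Q(x,y)=\sum_j|\phi_j(x)\phi_j(y)|$. Put
\[
w_j=\phi_j(0)^2,\qquad \Pi_r=\sum_{w_j\ge e^{-r}}\kb{\phi_j}{\phi_j},\qquad
N(r)=\Tr\Pi_r .
\]
Since $\phi_j(x)^2\le|\phi_j(x)|$, we have
\begin{equation}\label{diag}
\ip{\delta_x}{\Pi_r\delta_x}\le e^{r/2}Q(0,x).
\end{equation}
We need the following standard consequences of localization and Minami's estimate.
The proof is recalled in Appendix \ref{a-spacing}.

\begin{lemma}\label{spacing}
For almost every $V$ and all sufficiently large $r$,
\[
N(r)\le Cr^d,\qquad \sum_{w_j<e^{-r}}w_j\le Cr^de^{-r},
\]
and $|E_i-E_j|\ge r^{-2d-2}$ whenever $i\ne j$ and $w_i,w_j\ge e^{-r}$.
\end{lemma}

In the rest of this section we fix such a $V$. We write
\[
\ell=\log t,\qquad \Pi=\Pi_{\ell-\sqrt\ell},\qquad \Pi^+=\Pi_{\ell+\sqrt\ell},\qquad
N=\Tr\Pi,\qquad N^+=\Tr\Pi^+ .
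\]
Let $\cU_t\cong U(N)$ be the group of unitaries that act as the identity on
$\ker\Pi$. For integers $k,k'\ge0$, let
$\Theta(U)=U^{\otimes k}\otimes\overline U^{\otimes k'}$.

\begin{theorem}\label{inv}
For all $k,k'$ and all sufficiently large $t$,
\[
\sup_{O,O'\in\cU_t}\big\|\EW\,\Theta(OU_tO')-\EW\,\Theta(U_t)\big\|
\le e^{-\sqrt\ell/3}.
\]
\end{theorem}

\begin{proof}
Put $n=k+k'$. Constants may depend on $n$ and $\sigma$, but not on $t$. For a bounded
operator $A$, let $A_{(i)}$ denote $A$ acting on the $i$th tensor factor, and set
\[
\theta(A)=\sum_{i\le k}A_{(i)}-\sum_{i>k}(A^{\mathsf T})_{(i)} .
\]
The map $\theta$ is complex linear, preserves commutators, and satisfies
$\|\theta(A)\|\le n\|A\|$. If $A$ is self-adjoint, so is $\theta(A)$, and
$\Theta(e^{iA})=e^{i\theta(A)}$. It\^o's formula gives
\[
\EW\,\Theta(U_t)=\exp\Big(t\Big[-i\theta(H)-\frac{\sigma^2}2\theta(P)^2\Big]\Big).
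\]

\smallskip
{\bf Step 1. The energy estimate.}
Fix a large $t$, and define
\[
v=\frac{\Pi_{4\ell}\delta_0}{\|\Pi_{4\ell}\delta_0\|},\qquad
B=\theta(\kb vv),\qquad
T_s=\exp\Big(s\Big[-i\theta(H)-\frac{\sigma^2}2B^2\Big]\Big).
\]
By Lemma \ref{spacing}, $\|v-\delta_0\|\le C\ell^{d/2}t^{-2}$. Both semigroups are
contractive, so Duhamel's formula yields
\begin{equation}\label{trunc}
\|T_t-\EW\,\Theta(U_t)\|\le C\ell^{d/2}t^{-1}.
\end{equation}

Split each tensor factor as $\Ran\Pi_{4\ell}\oplus\ker\Pi_{4\ell}$. Both $H$ and
$\kb vv$ preserve this splitting, and $\kb vv$ vanishes on the second part. On each
of the resulting $2^n$ summands we therefore have $B=B^0\otimes I$, and $T_s$ is the
tensor product of a unitary with a contraction semigroup $T_s^0$. Here $B^0$ and
$T_s^0$ act on a space of dimension at most $N(4\ell)^n$, and
\[
\frac{d}{ds}\|T^0_s\|_2^2=-\sigma^2\|B^0T^0_s\|_2^2,\qquad\text{so}\qquad
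\sigma^2\int_0^t\|B^0T^0_s\|_2^2\,ds\le N(4\ell)^n .
\]
The integrand is nonincreasing, because $B^0T^0_{s+u}=(B^0T^0_s)T^0_u$. Hence
\begin{equation}\label{energy}
\|BT_s\|\le\varepsilon:=\sigma^{-1}N(4\ell)^{n/2}t^{-1/2}\le\ell^Ct^{-1/2}
\qquad\text{for all }s\ge t .
\end{equation}

\smallskip
{\bf Step 2. Commutators.}
The seminorm $p(A)=\|\theta(A)T_t\|$ satisfies
\begin{equation}\label{leib}
p(A)\le n\|A\|,\qquad p([A,A'])\le n\|A\|\,p(A')+n\|A'\|\,p(A).
\end{equation}
Put $v_s=e^{isH}v$ and $F_{s,s'}=\kb{v_s}{v_{s'}}$. We claim that, for $\tau\ge2$,
\begin{equation}\label{Fss}
p(F_{s,s'})\le\tau^C\varepsilon\qquad\text{for all }s,s'\in[0,\tau].
\end{equation}

First let $s=s'$. We have $\theta(F_{s,s})=e^{is\theta(H)}Be^{-is\theta(H)}$ and
\[
e^{-is\theta(H)}T_t=T_{t+s}
+\frac{\sigma^2}2\int_0^se^{-i(s-u)\theta(H)}B^2T_{t+u}\,du .
\]
Thus \eqref{energy} gives $p(F_{s,s})\le C\tau\varepsilon$.

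Next let $|s-s'|\le1/(2\|H\|)$, so that $|\ip{v_s}{v_{s'}}|\ge1/2$. For
$F=F_{s',s'}$ and any $A$,
\[
AF=\tfrac12[A,F]+\tfrac12[[A,F],F]+\ip{v_{s'}}{Av_{s'}}F .
\]
Take $A=F_{s,s}$, for which $AF=\ip{v_s}{v_{s'}}F_{s,s'}$. By \eqref{leib},
$p(F_{s,s'})\le C\tau\varepsilon$.

Finally, for any $s,s'$ with midpoint $u$,
\[
F_{s,s'}=[F_{s,u},F_{u,s'}]+\ip{v_{s'}}{v_s}F_{u,u}.
\]
So doubling the allowed value of $|s-s'|$ multiplies the bound by at most $2n+1$.
After $O(\log\tau)$ doublings we obtain \eqref{Fss}.

\smallskip
{\bf Step 3. Isolating the eigenfunctions.}
Let $\chi$ be the law of the sum of $\lceil\ell\rceil$ independent variables, each
uniform on $[0,6(4\ell)^{2d+2}]$. It is supported in $[0,\tau]$ with
$\tau\le\ell^C$, and
\[
\Big|\int e^{is\omega}\chi(ds)\Big|\le3^{-\ell}\le t^{-1}
\qquad\text{if }|\omega|\ge(4\ell)^{-2d-2}.
\]
Let $\phi_j\in\Ran\Pi$. Since $v\in\Ran\Pi_{4\ell}$, the spacing bound in Lemma
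\ref{spacing} gives
\[
\Big\|\int e^{-isE_j}v_s\,\chi(ds)-\ip{\phi_j}{v}\phi_j\Big\|\le t^{-1}.
\]
Also $|\ip{\phi_j}{v}|\ge\sqrt{w_j}\ge t^{-1/2}e^{\sqrt\ell/2}$. Integrating
$e^{-isE_j}F_{s,0}$ and $e^{isE_j}F_{0,s}$ against $\chi$, and using
\eqref{energy}--\eqref{Fss}, we find
\[
p(\kb{\phi_j}{v})+p(\kb{v}{\phi_j})
\le2t^{1/2}e^{-\sqrt\ell/2}\big(\tau^C\varepsilon+nt^{-1}\big)
\le\ell^Ce^{-\sqrt\ell/2}.
\]
For $\phi_i,\phi_j\in\Ran\Pi$, the identity
\[
\kb{\phi_i}{\phi_j}=\big[\kb{\phi_i}{v},\kb{v}{\phi_j}\big]+\delta_{ij}F_{0,0}
\]
now gives a bound of the same form for $p(\kb{\phi_i}{\phi_j})$.

Every $O\in\cU_t$ is $e^{iA}$ for some self-adjoint $A=\Pi A\Pi$ with $\|A\|\le\pi$.
Therefore
\[
\|(\Theta(O)-I)T_t\|=\Big\|\int_0^1e^{iu\theta(A)}\theta(A)T_t\,du\Big\|
\le p(A)\le\pi N^2\ell^Ce^{-\sqrt\ell/2}.
\]
Since $H$, $v$ and $\Pi$ are real, $T_t^{\mathsf T}=T_t$ and $\cU_t$ is closed under
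transposition. Hence $\|T_t(\Theta(O')-I)\|$ obeys the same bound. Together with
\eqref{trunc} and $N\le C\ell^d$, this proves the theorem.
\end{proof}

We shall use Theorem \ref{inv} in the following form. Let $O_1,O_2$ be Haar
distributed on $\cU_t$, independent of each other and of $W$. From now on $\EW$
averages over them as well. Put
\[
\widehat U_t=O_1U_tO_2 .
\]
Call a family of functions $q_t(U)$ \emph{admissible} if, for some constant $C$, it
is a sum of at most $\ell^C$ terms of the following kind: a coefficient of modulus at
most $\ell^C$, times at most $C$ factors $\ip{u}{Uu'}$ or $\overline{\ip{u}{Uu'}}$.
The coefficients and the unit vectors $u,u'$ may depend on $V$ and $t$.

\begin{corollary}\label{haar}
As $t\to\infty$, the following hold.
\begin{enumerate}
\item[(i)] If $q_t$ is admissible, then $\EW q_t(U_t)-\EW q_t(\widehat U_t)\to0$. If
in addition $q_t$ is uniformly bounded on unitaries and $q_t(\widehat U_t)$ converges
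in probability to a constant, then $q_t(U_t)$ converges in probability to the same
constant.
\item[(ii)] There is $O_0\in\cU_t$, a function of $U_t$, such that
\[
\EW\|(U_t-O_0)\Pi\|_2^2\le2(N^+-N)+o(1).
\]
The matrix $\widehat O=O_1O_0O_2$ is Haar distributed on $\cU_t$.
\end{enumerate}
\end{corollary}

\begin{proof}
Each product in $q_t$ is a matrix element of some $\Theta(U)$ between unit vectors,
and $\ell^Ce^{-\sqrt\ell/3}\to0$. This gives the first claim in (i). For the second,
apply the first to $|q_t-c|^2$, where $c$ is the limit.

For (ii), take a polar decomposition $\Pi U_t\Pi=O_0M$ with $O_0\in\cU_t$ and
$0\le M\le\Pi$. Then
\[
\|(U_t-O_0)\Pi\|_2^2=2N-2\Tr M\le2N-2\Tr M^2=2\|(I-\Pi)U_t\Pi\|_2^2 .
\]
By Proposition \ref{cone} and Lemma \ref{spacing},
\begin{equation}\label{frozen}
\EW\|(I-\Pi^+)(U_t-e^{-itH})\|_2^2=\EW\|(U_t-e^{-itH})(I-\Pi^+)\|_2^2
\le C\ell^de^{-\sqrt\ell}.
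\end{equation}
Since $(I-\Pi^+)e^{-itH}\Pi=0$ and $\Pi^+-\Pi$ has rank $N^+-N$, the bound follows.
The last claim holds by invariance of Haar measure.
\end{proof}

\section{Proof of Theorem \ref{thm1} and Corollary \ref{cor1}}\label{s-1}

It remains to locate the subspace $\Ran\Pi_r$ in space. The next proposition is
proved below, together with Proposition \ref{profile}.

\begin{proposition}\label{shape}
As $r\to\infty$, the following hold.
\begin{enumerate}
\item[(i)] $r^{-d}N(r)\to\kappa$, and $r^{-d}\Tr(f(X/r)\Pi_r)\to\int f\varrho$ for
every $f\in C_c(\R^d)$. Both limits hold in $L^1(\PP)$.
\item[(ii)] Almost surely, $\|(I-\Pi_r)\delta_x\|=O(r^{-p})$ for every $x$ and every
$p$.
\end{enumerate}
\end{proposition}

To prove convergence in probability or in distribution, it suffices to find, in every
sequence of times tending to infinity, a subsequence along which it holds. Each
argument below uses finitely many limits in probability that involve only $V$. We
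pass to a subsequence along which these hold almost surely, and then fix $V$. In
particular, we may assume that $N/\ell^d\to\kappa$ and $N^+/\ell^d\to\kappa$.
Corollary \ref{haar}(ii) then becomes
\begin{equation}\label{close}
\EW\|(U_t-O_0)\Pi\|_2^2=o(N).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm1} from Proposition \ref{shape}]
By Proposition \ref{shape}(ii), $\Pi\to I$ strongly. Hence
$\psi'=\Pi\psi_0/\|\Pi\psi_0\|$ tends to $\psi_0$. The vectors $O_2\psi'$ and
$\zeta=\widehat O\psi'$ are uniform on the unit sphere of $\Ran\Pi$, and the first is
independent of $U_t$. By \eqref{close},
\[
\EW\|\widehat U_t\psi'-\zeta\|^2=\EW\|(U_t-O_0)O_2\psi'\|^2
=N^{-1}\EW\|(U_t-O_0)\Pi\|_2^2\to0 .
\]

Let $f\in C_c(\R^d)$ be real, and put $F=f(X/\ell)$. The variable
$\ip{\zeta}{F\zeta}$ has variance at most $\|f\|_\infty^2/N$. Its mean
$N^{-1}\Tr(F\Pi)$ tends to $\kappa^{-1}\int f\varrho$, by Proposition \ref{shape}(i)
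and the uniform continuity of $f$. Thus the function
\[
q_t(U)=\sum_xf(x/\ell)\,|\ip{\delta_x}{U\psi_0}|^2
\]
satisfies $q_t(\widehat U_t)\to\kappa^{-1}\int f\varrho$ in probability. It is
admissible and bounded, so Corollary \ref{haar}(i) gives \eqref{lim1} for
$f\in C_c(\R^d)$. The limit is a probability measure, so \eqref{lim1} extends to all
bounded continuous $f$.

If $\psi_0$ is deterministic and finitely supported, Proposition \ref{cone} gives
\[
\E\sum_{|x|>R_0\ell}|x|^p|\psi_t(x)|^2\to0 .
\]
Now \eqref{lim2} follows from \eqref{lim1} with $f(u)=\min(|u|,R_0)^p$ and bounded
convergence.
\end{proof}

We turn to the proof of Proposition \ref{shape}. The first step is an approximate
triangle inequality for $-\log|G|$.

\begin{lemma}\label{green}
There are $C,c>0$ such that, for all $z=E+i\eta$ with $E\in J$ and $0<\eta\le1$, all
$0<\epsilon<1$, and all sites $x,x',y$,
\begin{align}
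&\PP\big(|G(x,y;z)|>1/\epsilon\big)\le C\epsilon^c,\label{g1}\\
&\PP\big(|G(x,y;z)|<\epsilon\big)\le C\epsilon^c\qquad\text{if }|x-y|\le1,\label{g2}\\
&\PP\big(|G(x,x';z)|<\epsilon\,|G(x,y;z)G(y,x';z)|\big)\le C\epsilon^c.\label{g3}
\end{align}
\end{lemma}

\begin{proof}
We use the a priori bound of the fractional moment method \cite{AM,AW}: the Green
function $G_S$ of the restriction of $H$ to any $S\subset\Z^d$ satisfies
$\E|G_S(x,y;z)|^{1/4}\le C$, uniformly in $S,x,y,z$. This gives \eqref{g1}.

For \eqref{g2}, let $S$ consist of $x$ and its neighbours. By the Schur complement
formula, the matrix $(G(u,u';z))_{u,u'\in S}$ is the inverse of $M=H_S-z-\Sigma$.
Each entry of $\Sigma$ is a sum of boundedly many values of $G_{S^c}$. Hence $\Sigma$
does not depend on $V|_S$, and
\[
\PP(|\det M|>1/\epsilon)\le C\epsilon^c .
\]
Since $x$ has no neighbour outside $S$, the row and column of $\Sigma$ indexed by $x$
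vanish. In particular, $M_{xy}=-1$ when $|x-y|=1$.

By Cramer's rule, $q=G(x,y;z)\det M$ is a cofactor of $M$. It is affine in each of
the $m$ variables $V_u$, $u\in S\setminus\{x,y\}$. The coefficient of their product
is $1$ if $y=x$, and $\pm M_{xy}$ otherwise. Any such polynomial satisfies
\[
\PP(|q|<\epsilon^m)\le2m\|g\|_\infty\epsilon .
\]
To see this, write $q=V_uq_1+q_0$. If $|q_1|\ge\epsilon^{m-1}$, the inequality
$|q|<\epsilon^m$ confines $V_u$ to an interval of length $2\epsilon$, and we may
apply induction to $q_1$. The last two displays imply \eqref{g2}.

For \eqref{g3}, the Schur complement formula at the site $y$ gives
\[
G(y,y)=\frac1\xi,\qquad G(x,y)=\frac a\xi,\qquad G(y,x')=\frac b\xi,\qquad
G(x,x')=A+\frac{ab}\xi,
\]
where $a$, $b$, $A$ and $\xi-V_y$ do not depend on $V_y$. We may assume that
$ab\ne0$ and $\epsilon<1/4$. With $A'=A/(ab)$, the event in \eqref{g3} is
$|\xi(1+A'\xi)|<\epsilon$. By \eqref{g1} and \eqref{g2}, we have
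$\epsilon^{1/2}\le|\xi|\le\epsilon^{-1/4}$ outside an event of probability at most
$C\epsilon^c$. When both conditions hold, $|1+A'\xi|<\epsilon^{1/2}$, and so
$|A'|\ge\epsilon^{1/4}/2$. Then $V_y$ lies in an interval of length
$4\epsilon^{1/4}$ determined by the other variables. This proves \eqref{g3}.
\end{proof}

Borel transforms have finite boundary values almost everywhere. By Fubini's theorem,
there is a Borel set $J_0\subset J$ of full measure such that, for $E\in J_0$, all
the values $G(x,y;E+i0)$ exist almost surely. By Fatou's lemma,
\eqref{g1}--\eqref{g3} also hold for these values. Put
\[
\Gamma_z(x,y)=-\log|G(x,y;z)|,
\]
and write $\Gamma_E$ when $z=E+i0$. By \eqref{g3},
\begin{equation}\label{tri}
\Gamma_z(x,x')\le\Gamma_z(x,y)+\Gamma_z(y,x')+Y,\qquad
Y\ge0,\quad \|Y\|_{L^p(\PP)}\le C_p,
\end{equation}
for every $1\le p<\infty$. The error $Y$ depends on $x,y,x',z$, but $C_p$ does not.
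Iterating along a lattice path, and using \eqref{g1} and \eqref{g2}, we get
\begin{equation}\label{Lp}
\|\Gamma_z(x,y)\|_{L^p(\PP)}\le C_p(1+|x-y|),
\end{equation}
uniformly in $z$.

\begin{lemma}\label{sub}
For $E\in J_0$, the limit $L_E$ exists and extends to a seminorm with
$L_E(u)\le C|u|$, where $C$ does not depend on $E$. Moreover,
\[
\E|\Gamma_E(0,x)-L_E(x)|=o(|x|)\qquad\text{as }|x|\to\infty .
\]
\end{lemma}

\begin{proof}
For a large constant $C$, the function $x\mapsto\E\Gamma_E(0,x)+C$ is nonnegative,
even and subadditive. This follows from \eqref{g1}, \eqref{tri}, stationarity and the
symmetry of $G$. Fekete's lemma and \eqref{Lp} give the limit $L_E$. It is even,
homogeneous, subadditive and at most $C|x|$, so it extends to a seminorm.

By \eqref{tri} and \eqref{Lp},
\begin{equation}\label{lip}
\E|\Gamma_E(0,x)-\Gamma_E(0,y)|\le C(1+|x-y|).
\end{equation}
Fix $x\ne0$ and $m\ge1$. Iterating \eqref{tri} gives
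\[
\Gamma_E(0,kmx)\le\sum_{i=0}^{k-1}\Gamma_E\big(imx,(i+1)mx\big)+Y_k,\qquad
Y_k\ge0,\quad\E Y_k\le Ck .
\]
The shift by $mx$ is ergodic. The $L^1$ ergodic theorem and \eqref{lip} therefore
imply
\[
\limsup_{n\to\infty}\E\Big(\frac{\Gamma_E(0,nx)}n-L_E(x)\Big)_+
\le\Big|\frac{\E\Gamma_E(0,mx)}m-L_E(x)\Big|+\frac Cm .
\]
The right side tends to zero as $m\to\infty$. Since the mean of $\Gamma_E(0,nx)/n$
tends to $L_E(x)$, we obtain convergence in $L^1$.

Finally, given $\epsilon>0$, every sufficiently large $y\in\Z^d$ lies within
$\epsilon|y|$ of a point $nx$, with $x$ in a fixed finite set. So \eqref{lip} gives
the assertion.
\end{proof}

\begin{proof}[Proof of Propositions \ref{profile} and \ref{shape}]
Set $L_E=0$ for $E\notin J_0$. By Lemma \ref{sub}, $\varrho$ is well defined, even,
and equal to $1$ near the origin.

\smallskip
{\bf Step 1. From the Green function to eigenfunctions.}
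Fix $x\ne0$, and consider the extended real-valued function
\[
\alpha(E)=\limsup_{\eta\downarrow0}\log\Big|\frac{G(x,x;E+i\eta)}{G(0,x;E+i\eta)}\Big| .
\]
It does not depend on $V_x$. Since the spectrum is simple,
$-i\eta\,G(y,x;E_j+i\eta)\to\phi_j(y)\phi_j(x)$. Hence
$\alpha(E_j)=\log|\phi_j(x)/\phi_j(0)|$ whenever $\phi_j(x)\ne0$.

The spectral averaging formula \cite{SW} states that $\int_\R\mu_x(\cdot)\,dV_x$ is
Lebesgue measure, for any values of the other variables. So for every Borel function
$\Phi\ge0$,
\begin{equation}\label{avg}
\E\sum_j\phi_j(x)^2\,\Phi\Big(E_j,\log\Big|\frac{\phi_j(x)}{\phi_j(0)}\Big|\Big)
\le\|g\|_\infty\int_J\E\,\Phi\big(E,\Gamma_E(0,x)-\Gamma_E(x,x)\big)\,dE .
\end{equation}
Here and below, terms with $\phi_j(x)=0$ are omitted. Also, for every $x$ and
$p\ge1$,
\begin{equation}\label{self}
\E\sum_j\phi_j(x)^2\big|\log|\phi_j(x)|\big|^p\le C_p\,\E\sum_j|\phi_j(x)|
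\le C_p\sum_y\E\,Q(x,y)\le C_p' .
\end{equation}

Take $\Phi(E,s)=|s|^p$ in \eqref{avg}. With \eqref{Lp} and \eqref{self}, this shows
that
\[
\E\sum_j\phi_j(x)^2|\log w_j|^p<\infty\qquad\text{for all $x$ and $p$.}
\]
Proposition \ref{shape}(ii) follows, because
$\|(I-\Pi_r)\delta_x\|^2\le r^{-p}\sum_j\phi_j(x)^2|\log w_j|^p$.

Next take $\Phi(E,s)=|s-L_E(x)|$. Lemma \ref{sub}, dominated convergence in $E$
(justified by \eqref{Lp}), and \eqref{self} give
\begin{equation}\label{rate}
\E\sum_j\phi_j(x)^2\,\big|\log w_j+2L_{E_j}(x)\big|=o(|x|).
\end{equation}

\smallskip
{\bf Step 2. The profile.}
Fix $R'>0$ and $\epsilon>0$. Partition $\R^d$ into cubes of side $\epsilon$, and let
$[u]$ be the centre of the cube that contains $u$. Put
$J(u)=\{E\in J:2L_E(u)\le1\}$. The conditions $w_j\ge e^{-r}$ and $E_j\in J([x/r])$
are equivalent unless
\[
|\log w_j+2L_{E_j}(x)|>\epsilon r\qquad\text{or}\qquad
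|2L_{E_j}([x/r])-1|\le C\epsilon .
\]
By \eqref{rate}, Markov's inequality and $\E\mu_x=\nu$,
\begin{multline}\label{err}
\limsup_{r\to\infty}\ r^{-d}\sum_{|x|\le R'r}
\E\big|\ip{\delta_x}{\Pi_r\delta_x}-\mu_x\big(J([x/r])\big)\big|\\
\le\int_{|u|\le R'}\nu\{E:|2L_E(u)-1|\le C'\epsilon\}\,du .
\end{multline}
For each $E$, the set $\{u:2L_E(u)=1\}$ has Lebesgue measure zero. So the right side
tends to zero with $\epsilon$. It also bounds
$\int_{|u|\le R'}|\varrho([u])-\varrho(u)|\,du$.

Let $f\in C_c(\R^d)$. The mean ergodic theorem, applied in each of finitely many
cubes, gives
\[
r^{-d}\sum_xf([x/r])\,\mu_x\big(J([x/r])\big)\longrightarrow
\int f([u])\varrho([u])\,du\qquad\text{in }L^1(\PP).
\]
Combining this with \eqref{err} and letting $\epsilon\to0$, we obtain
$r^{-d}\Tr(f(X/r)\Pi_r)\to\int f\varrho$ in $L^1(\PP)$.

Finally, \eqref{diag} and Assumption \ref{loc} imply
\begin{equation}\label{tail}
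\E\sum_{|x|>R_0r}\ip{\delta_x}{\Pi_r\delta_x}\longrightarrow0 .
\end{equation}
Hence $\varrho=0$ almost everywhere on $\{|u|>R_0\}$, and $r^{-d}N(r)\to\kappa$ in
$L^1(\PP)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
For $d=1$ and $\Im z>0$, the ratio $G(0,n;z)/G(0,0;z)$ is a product of $n$ half-line
Weyl functions. The logarithm of the modulus of each has mean $-\gamma(z)$; see
\cite[Chapter 12]{AW}. Thus
\[
\E\Gamma_z(0,n)=\E\Gamma_z(0,0)+n\gamma(z).
\]
Let $z=E+i\eta$ with $E\in J_0$, and let $\eta\downarrow0$. The expectations
converge, by the uniform integrability in \eqref{Lp}. The Thouless formula
$\gamma(z)=\int\log|z-E'|\,\nu(dE')$ gives $\gamma(z)\to\gamma(E)$. Hence
$L_E(u)=\gamma(E)|u|$. Integrating $1$ and $u^2$ over $|u|\le1/(2\gamma(E))$ yields
\[
\kappa=\int\gamma^{-1}d\nu,\qquad \int u^2\varrho(u)\,du=\frac1{12}\int\gamma^{-3}d\nu .
\]
The corollary follows from \eqref{lim2}.
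\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{s-2}

As in Section \ref{s-1}, we work along a subsequence with $V$ fixed. Put
$u_x=\Pi\delta_x$ for $x\in\Lambda$. By Proposition \ref{shape}(ii),
$\sqrt N\|\delta_x-u_x\|\to0$. Therefore
\begin{equation}\label{entries}
\sqrt N\ip{\delta_x}{\widehat U_t\delta_y}
=\sqrt N\ip{u_x}{\widehat Ou_y}
+\sqrt N\ip{O_1^*u_x}{(U_t-O_0)O_2u_y}+o(1),
\end{equation}
where the error is uniform in $W$, $O_1$ and $O_2$.

Averaging over $O_1$ and $O_2$ shows that the second term on the right has second
moment at most $N^{-1}\EW\|(U_t-O_0)\Pi\|_2^2$. This tends to zero by \eqref{close}.

For the first term, recall that a fixed corner of an $N\times N$ Haar unitary,
multiplied by $\sqrt N$, converges in distribution to a matrix of independent
standard complex Gaussians \cite{PR}. The Gram matrix of $(u_x)_{x\in\Lambda}$ tends
to the identity. So the matrix with entries \eqref{entries} has this Gaussian limit.

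Conditionally on $U_t$ and $O_2$, the variable $\sqrt N\ip{O_1^*u_x}{U_tO_2u_y}$ has
the law of $c\sqrt N\zeta_1$, where $0\le c\le1$ and $\zeta_1$ is a coordinate of a
uniform unit vector in $\mathbb C^N$. Thus every moment of \eqref{entries} is
bounded. It follows that all joint moments of these entries and their conjugates
converge to the Gaussian ones.

Every monomial in the variables $\sqrt N\ip{\delta_x}{U\delta_y}$ and their
conjugates is admissible. By Corollary \ref{haar}(i), the joint moments have the same
limits when $\widehat U_t$ is replaced by $U_t$. The Gaussian law is determined by
its moments, and $N\sim\kappa\ell^d$. Both assertions of the theorem follow. \qed

\section{Proof of Theorem \ref{thm3}}\label{s-3}

The theorem is a consequence of the following lemma.

\begin{lemma}\label{moments}
For every integer $m\ge1$, in probability,
\[
\ell^{-d}\Tr K_t^m\longrightarrow\frac\kappa2\int_0^1\frac{s^m\,ds}{\pi\sqrt{s(1-s)}} .
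\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm3} from Lemma \ref{moments}]
The case $m=1$ is the first assertion. The function $h$ is a uniform limit on $[0,1]$
of polynomials without constant term, and $K_t$ has rank $O(\ell^d)$. So the limit in
the lemma holds with $h(s)$ in place of $s^m$. It remains to note that
\[
\int_0^1\frac{h(s)\,ds}{\pi\sqrt{s(1-s)}}=2\log2-1 . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{moments}]
Write $A=A_t$. Assumption \ref{loc} gives
$\E\sum_{x\in A,\,y\notin A}Q(x,y)=O(\ell^{d-1})$. After passing to a subsequence and
fixing $V$, we may therefore assume that
\begin{equation}\label{area}
\sup_{|f|\le1}\|\one_Af(H)\one_{A^c}\|_2^2=o(N).
\end{equation}
Note that $\Pi$ is a function of $H$, because the spectrum is simple.

Consider $a=\Pi\one_A\Pi$ and $b=\Pi\one_D\Pi$ on $\Ran\Pi$. Proposition
\ref{shape}(i) extends to indicator functions of boxes, by approximation from above
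and below. Since $\varrho$ is even and $R\ge R_0$, we may assume that $\Tr a/N\to1/2$.
By \eqref{area},
\[
\Tr(a-a^2)=\|\one_A\Pi\one_{A^c}\|_2^2=o(N).
\]
By \eqref{tail}, we may also assume that the nonnegative operator $\Pi-a-b$ has trace
$o(N)$. Hence the empirical eigenvalue distributions of $a$ and $b$ both converge to
the measure with mass $1/2$ at each of $0$ and $1$.

From \eqref{frozen} and $N^+-N=o(N)$, we get
\[
\EW\big\|U_t-\Pi U_t\Pi-e^{-itH}(I-\Pi)\big\|_2^2=o(N).
\]
Since $D\subset A^c$, this and \eqref{area} show that the contractions
\[
M=\one_AU_t\one_D,\qquad M'=\one_A\Pi U_t\Pi\one_D
\]
satisfy $\EW\|M-M'\|_2^2=o(N)$. Both have range in $\ell^2(A)$, so
\[
\big|\Tr(MM^*)^m-\Tr(M'M'^*)^m\big|\le2m|A|^{1/2}\|M-M'\|_2 .
\]
As $|A|=O(N)$ and $K_t=MM^*$, we conclude that
\[
N^{-1}\Tr K_t^m-q_t(U_t)\to0\quad\text{in probability},\qquad\text{where}\quad
q_t(U)=N^{-1}\Tr(aUbU^*)^m .
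\]

The function $q_t$ is bounded by $1$ on unitaries. Expanding the trace in a basis of
$\Ran\Pi$ shows that it is admissible. Moreover,
\[
|q_t(\widehat U_t)-q_t(\widehat O)|\le2mN^{-1/2}\|(U_t-O_0)\Pi\|_2,
\]
which tends to zero in probability by \eqref{close}.

We now use Voiculescu's theorem \cite{HP,Voi}: two bounded sequences of deterministic
Hermitian matrices with limiting eigenvalue distributions become asymptotically free,
in probability, when one of them is conjugated by a Haar unitary. If $p_1,p_2$ are
free projections of trace $1/2$, the law of $p_1p_2p_1$ is an equal mixture of the
point mass at $0$ and the arcsine law on $[0,1]$; see \cite{HP}. Hence
\[
q_t(\widehat O)\longrightarrow\frac12\int_0^1\frac{s^m\,ds}{\pi\sqrt{s(1-s)}}
\qquad\text{in probability.}
\]
By Corollary \ref{haar}(i), $q_t(U_t)$ has the same limit. Since $N\sim\kappa\ell^d$,
the lemma follows.
\end{proof}

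\begin{appendices}

\section{Counting and spacing of eigenvalues}\label{a-spacing}

The spacing argument below is that of Klein and Molchanov \cite{KM}. It uses Minami's
estimate \cite{Min}: for $x\ne y$ and $\Im z>0$,
\begin{equation}\label{minami}
\E\det\big(\Im G(u,u';z)\big)_{u,u'\in\{x,y\}}\le\pi^2\|g\|_\infty^2 .
\end{equation}
The estimate is usually stated in finite boxes. It passes to $\Z^d$ by strong
resolvent convergence.

\begin{proof}[Proof of Lemma \ref{spacing}]
By Assumption \ref{loc}, $\sum_xe^{c_0|x|/2}Q(0,x)$ is almost surely finite. Put
$\Lambda_r=\{x\in\Z^d:|x|\le R_0r\}$. By \eqref{diag}, for all large $r$,
\begin{equation}\label{mass}
\sum_{x\notin\Lambda_r}\ip{\delta_x}{\Pi_r\delta_x}\le\frac1{10}.
\end{equation}
Hence $N(r)\le|\Lambda_r|+1\le Cr^d$, and
\[
\sum_{w_j<e^{-r}}w_j\le\sum_{k\ge0}N(r+k+1)e^{-r-k}\le Cr^de^{-r}.
\]

For an integer $n\ge2$, put $\eta=(n-1)^{-2d-2}$. Let $\Omega_n$ be the event that
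two distinct eigenfunctions $\phi_i,\phi_j$ have $|E_i-E_j|<\eta$, and that each has
mass at least $9/10$ in $\Lambda_n$. On this event, both eigenvalues lie within
$2\eta$ of one of $O(1/\eta)$ fixed points $E$. For that point,
\[
\Im(H-E-i\eta)^{-1}\ge\frac1{5\eta}\big(\kb{\phi_i}{\phi_i}+\kb{\phi_j}{\phi_j}\big).
\]
The Gram determinant of $\phi_i$ and $\phi_j$ restricted to $\Lambda_n$ is at least
$4/5$. The determinant is monotone on positive semidefinite matrices. So, by the
Cauchy--Binet formula, the sum of the determinants in \eqref{minami} over the pairs
$\{x,y\}\subset\Lambda_n$ is at least $\frac45(5\eta)^{-2}$. Markov's inequality
gives
\[
\PP(\Omega_n)\le C\eta\,|\Lambda_n|^2\le Cn^{-2}.
\]
Almost surely, only finitely many $\Omega_n$ occur. Taking $n=\lceil r\rceil$ and
using \eqref{mass}, we obtain the spacing bound.
\end{proof}

\section{The logarithmic light cone}\label{a-cone}

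An eigenfunction with weight $w_j$ at the origin does not feel the noise before a
time of order $1/w_j$.

\begin{proposition}\label{cone}
For every $j$ and $t\ge0$,
\begin{equation}\label{slow}
\EW\|U_t\phi_j-e^{-itE_j}\phi_j\|^2=\EW\|U_t^*\phi_j-e^{itE_j}\phi_j\|^2
\le2\sigma^2tw_j .
\end{equation}
If $\psi_0$ is a deterministic, finitely supported unit vector, then
$\E|\psi_t(x)|^2\le C\sqrt t\,e^{-c_0|x|}$ for $t\ge1$.
\end{proposition}

\begin{proof}
The two norms in \eqref{slow} are equal because $U_t$ is unitary. The vector
$y(s)=e^{isE_j}\EW U_s\phi_j-\phi_j$ satisfies
\[
y'=-i(H-E_j)y-\frac{\sigma^2}2P(y+\phi_j),\qquad y(0)=0 .
\]
Therefore
\[
0\le\|y(t)\|^2=-\sigma^2\int_0^t\big(\|Py\|^2+\Re\ip{Py}{P\phi_j}\big)\,ds .
\]
Since $\|P\phi_j\|^2=w_j$, the Cauchy--Schwarz inequality gives
$\int_0^t\|Py\|^2ds\le tw_j$. The left side of \eqref{slow} equals
\[
-2\Re\ip{\phi_j}{y(t)}=\sigma^2\int_0^t\Re\ip{P\phi_j}{Py+P\phi_j}\,ds
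\le2\sigma^2tw_j .
\]

For the second claim, write $\psi_t(x)=\sum_j\phi_j(x)\ip{U_t^*\phi_j}{\psi_0}$. By
\eqref{slow},
\[
\EW|\psi_t(x)|^2\le\EW|\psi_t(x)|
\le\sum_{x'}|\psi_0(x')|\,Q(x,x')+\sigma\sqrt{2t}\,Q(0,x).
\]
Averaging over $V$ and using Assumption \ref{loc} completes the proof.
\end{proof}

\end{appendices}

\end{document}
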